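# The strong Atiyah conjecture for free orthogonal and free unitary quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every matrix over the Hopf algebra of $O_N^+$ or $U_N^+$ has integer von Neumann rank. Equivalently, these algebras embed in skew fields of affiliated operators. Consequently the $L^2$-Betti numbers of all their modules are integers or infinite, and no non-scalar self-adjoint polynomial in the generators has an atom. The same holds for the free symplectic quantum groups and for free products.

## 1. Introduction

Let $G$ be a compact quantum group of Kac type, with Hopf $*$-algebra $\mathrm{Pol}(G)$, Haar trace $h$ and von Neumann algebra $M=L^\infty(G)$. Let $\mathcal U$ be the algebra of operators affiliated with $M$. The *rank* $\operatorname{rk}a$ of a matrix $a$ over $\mathcal U$ is the value of $\mathrm{Tr}\otimes h$ on its range projection.

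We say that $G$ has the **Atiyah property** if $\operatorname{rk}a\in\mathbb Z$ for every matrix $a$ over $\mathrm{Pol}(G)$. For the dual of a torsion-free discrete group, this is the strong Atiyah conjecture over $\mathbb C$.

Up to isomorphism, there are three families of Van Daele–Wang free quantum groups of Kac type.

- $\mathrm{Pol}(O_N^+)$ has self-adjoint generators $u_{ij}$ and relations $uu^t=u^tu=1$.
- $\mathrm{Pol}(U_N^+)$ has generators $v_{ij}$, with $v$ and $\bar v=(v_{ij}^*)$ unitary.
- For even $N$, $\mathrm{Pol}(O_J^+)$ is the quotient of $\mathrm{Pol}(U_N^+)$ by $v=J\bar vJ^{-1}$, where $J$ is the standard symplectic matrix.

**Previous results.** Härtel [H] constructed a Gröbner basis and verified a free resolution for $\mathrm{Pol}(O_N^+)$, with the aim of computing $L^2$-Betti numbers. These vanish, by Collins–Härtel–Thom [CHT] and Vergnioux [Ve]. Those of $U_N^+$ were computed by Kyed–Raum [KR] and Bichon–Kyed–Raum [BKR]. These results concern the trivial module, whereas the Atiyah property concerns all modules.

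Motivated by the Atiyah conjecture for quantum groups, Banica, Collins and Zinn-Justin [BCZ] proved that a single generator $u_{ij}$ has no atoms. Kyed and Thom [KT] proposed the conjecture that, under suitable assumptions on torsion, $\mathrm{Pol}(G)$ lies in a skew field inside $\mathcal U$. They proved it when $G$ is coamenable and $\mathrm{Pol}(G)$ is a domain. Among the families above with $N\ge2$, this covers only $O_2^+$ and $SU(2)$. Voigt [Vo] proved torsion-freeness and the Baum–Connes conjecture for the duals of the free orthogonal quantum groups.

Integrality of ranks is known for free groups (Linnell [Li]), free atomless variables (Shlyakhtenko–Skoufranis [SS]) and tuples of maximal free entropy dimension (Mai–Speicher–Yin [MSY]). The generators of $O_N^+$ fall under none of these. To my knowledge, even the absence of atoms for general polynomials was open for every $N\ge3$.

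**Theorem A.** *For every $N\ge2$, the quantum groups $O_N^+$, $U_N^+$ and, for even $N$, $O_J^+$ have the Atiyah property. Equivalently, $\mathrm{Pol}(G)$ is contained in a skew field $\mathbb D\subset\mathcal U$.*

**Theorem B.** *The Atiyah property is preserved by free products of compact quantum groups of Kac type.*

For duals of discrete groups, Theorem B is due to Sánchez-Peralta [SP].

**Corollary C.** *Let $G$ be a finite free product of quantum groups from Theorem A.*

1. *Every nonzero element of $\mathrm{Pol}(G)$ acts injectively on $L^2(G)$. Every non-scalar self-adjoint element of $\mathrm{Pol}(G)$, or of $\mathbb D$, has an atomless distribution.*
2. *For every $\mathrm{Pol}(G)$-module $X$ and every $k$, we have $\dim_M\operatorname{Tor}_k^{\mathrm{Pol}(G)}(M,X)\in\mathbb N\cup\{\infty\}$.*

**Corollary D.** *For $n\ge2$, the ranks of matrices over $\mathrm{Pol}(S_{n^2}^+)$ are exactly the non-negative integer multiples of $1/n^2$.*

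We do not treat quantum permutation groups $S_N^+$ for non-square $N$.

**Method.** The columns of $u$ grade $\mathrm{Pol}(O_N^+)$ by the free product $\mathbb Z_2^{*N}$. We build the part supported on one free factor by adding the edges of a tree one at a time. The algebras met along the way have many derivations (§4). Quantum symmetry forces these derivations to respect all finite-rank commutator relations (§3). This determines those relations, and it shows that each new edge amounts to two successive extensions of division rings (§5). A degeneration argument for quiver representations then reaches the whole algebra (§6).

## 2. Ranks and division rings

In this section $(M,h)$ is any von Neumann algebra with a faithful normal tracial state. We use standard facts about $\mathcal U$ and its dimension theory [R].

For a matrix $a$ with $n$ columns, $\operatorname{null}a=n-\operatorname{rk}a$ is the dimension of the right module $\ker a\subset\mathcal U^n$. A square matrix is invertible over $\mathcal U$ if and only if its nullity is zero. Trace-preserving embeddings extend to affiliated operators and preserve rank.

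A subspace $\mathcal M\subset\mathcal U$ containing $1$ is called **integral** if all matrices over it have integer rank.

**Lemma 2.1.** *Let $a(t)\in M_n(\mathcal U)[t]$ with $a(0)$ invertible. Then $a(t)$ is invertible for all but countably many $t\in\mathbb C$.*

*Proof.* We may assume $a(0)=1$. If $a(t)$ is singular, then $t^{-1}$ is an eigenvalue of the companion matrix. Eigenspaces for distinct eigenvalues are independent, so their dimensions have a finite sum. ∎

Fix a trace-preserving circle action $\alpha$ on $M$, possibly trivial. Put
$$\mathcal V_n=\{y\in\mathcal U:\alpha_t(y)=t^ny\text{ for all }t\},\qquad \mathcal V=\bigoplus_{n\in\mathbb Z}\mathcal V_n,\qquad \Lambda=\mathcal V\otimes\mathcal V^{op}.$$
All unadorned tensor products are algebraic and over $\mathbb C$. We identify $\mathcal V$-bimodules with left $\Lambda$-modules.

A matrix is *homogeneous* if $a_{ij}\in\mathcal V_{r_i-c_j}$ for some integers $r_i,c_j$. Its kernel projection is then homogeneous, as is its inverse if it has one. A *graded division ring* will mean a unital graded subalgebra $\mathcal D\subset\mathcal V$ in which all nonzero homogeneous elements are invertible. Bases and Gaussian elimination work as usual for graded $\mathcal D$-modules.

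Give $\mathcal U\otimes\mathcal U$ the outer bimodule structure. Then $dy=y\otimes1-1\otimes y$ is a derivation. We also write $dy$ for its image in
$$\Omega_{\mathcal D}:=\mathcal V\otimes_{\mathcal D}\mathcal V=(\mathcal V\otimes\mathcal V)/\Lambda\,d\mathcal D .$$

The next lemma is a graded form of a well-known argument of Linnell [Li].

**Lemma 2.2.** *Every graded division ring lies in a skew field inside $\mathcal U$. For a graded subspace $1\in\mathcal M\subset\mathcal V$, the following are equivalent.*

1. *All homogeneous matrices over $\mathcal M$ have integer rank.*
2. *$\mathcal M$ lies in a graded division ring $\mathcal D$ with $\Lambda\,d\mathcal D=\Lambda\,d\mathcal M$.*
3. *$\mathcal M$ lies in a skew field inside $\mathcal U$.*
4. *$\mathcal M$ is integral.*

*Proof.* A graded division ring is a skew field or a skew Laurent polynomial ring over one, so it is an Ore domain. Let $y$ be a nonzero element whose lowest component has degree $k$. Lemma 2.1, applied to the polynomial $t^{-k}\alpha_t(y)$, shows that $y$ is invertible in $\mathcal U$. So the Ore field embeds in $\mathcal U$. This proves the first assertion and (2)⇒(3). The implications (3)⇒(4)⇒(1) are clear.

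Assume (1). Consider the Schur complements $y=m-ra^{-1}c\in\mathcal V$ of homogeneous matrices $\begin{pmatrix}a&c\\ r&m\end{pmatrix}$ over $\mathcal M$, where $a$ is invertible or empty and $m$ is $1\times1$. By (1), $\operatorname{rk}y\in\{0,1\}$, so $y$ is zero or invertible.

Given a second such element $y'$, the matrices
$$\begin{pmatrix}a&0&c\\0&a'&c'\\ r&r'&m+m'\end{pmatrix},\qquad
\begin{pmatrix}a&0&c&0\\0&a'&0&c'\\0&r'&-1&m'\\ r&0&m&0\end{pmatrix},\qquad
\begin{pmatrix}a&c&0\\ r&m&1\\0&-1&0\end{pmatrix}$$
represent $y+y'$ (for equal degrees), $yy'$ and $y^{-1}$ (for $y\neq0$) in the same way. So these elements span a graded division ring $\mathcal D\supset\mathcal M$. Finally, $d(a^{-1})=-a^{-1}(da)a^{-1}$ gives $d\mathcal D\subset\Lambda\,d\mathcal M$. ∎

The following criterion is a graded, relative version of an argument of Mai, Speicher and Yin [MSY].

**Lemma 2.3.** *Let $\mathcal D$ be a graded division ring and $\mathcal M$ a graded $\mathcal D$-bimodule with $\mathcal D\subset\mathcal M\subset\mathcal V$. Put*
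$$\widetilde{\mathcal M}=\mathcal V\otimes_{\mathcal D}(\mathcal M/\mathcal D)\otimes_{\mathcal D}\mathcal V,\qquad [m]=1\otimes m\otimes1 .$$
*If the $\Lambda$-linear map $\widetilde{\mathcal M}\to\Omega_{\mathcal D}$, $[m]\mapsto dm$, is injective, then $\mathcal M$ is integral.*

*Proof.* We show that a homogeneous matrix $a$ over $\mathcal M$ has integer rank, by induction on its number of rows. Let $\xi$ and $\eta$ be the projections onto $\ker a$ and $\ker a^*$. If either is zero, we are done.

Otherwise choose invertible homogeneous matrices $B,C$ over $\mathcal D$ with
$$B\xi=\begin{pmatrix}\xi_0\\0\end{pmatrix},\qquad \eta C=(\eta_0\ \ 0),$$
where the rows of $\xi_0$ are left independent and the columns of $\eta_0$ are right independent over $\mathcal D$. Write accordingly
$$C^{-1}aB^{-1}=\begin{pmatrix}a_0&*\\ a_1&*\end{pmatrix}.$$
Then $\eta_0a_0=0$ and $a_0\xi_0=0$, so $\eta_0(da_0)\xi_0=0$. By injectivity, $\eta_0[a_0]\xi_0=0$.

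The independence of the columns of $\eta_0$ and the rows of $\xi_0$ forces the entries of $a_0$ to vanish in $\mathcal M/\mathcal D$. So $a_0$ is a matrix over $\mathcal D$, and $a_0\xi_0=0$ gives $a_0=0$. Every kernel vector of $C^{-1}aB^{-1}$ has zero second block. Hence $\operatorname{null}a=\operatorname{null}a_1$, and $a_1$ has fewer rows than $a$. ∎

## 3. Derivations on coideal subalgebras

Let $G$ be any compact quantum group of Kac type, $A=\mathrm{Pol}(G)$ and $M=L^\infty(G)$. Let $\mathcal W$ be the algebra of operators affiliated with $M\bar\otimes M^{op}$. It contains $\mathcal U\otimes\mathcal U^{op}$ and $\mathcal H=L^2(M\bar\otimes M^{op})$.

We make $\mathcal W$ a $\mathcal U$-bimodule by $bwc=(b\otimes c^{op})w$. Products of elements of $\mathcal U$ with elements of $\mathcal W$ always refer to this structure, and we usually omit the superscript $op$.

A *coideal subalgebra* is a unital $*$-subalgebra $P\subset A$ with $\Delta(P)\subset A\otimes P$.

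**Proposition 3.1.** *Let $P$ be a coideal subalgebra and $\delta:P\to\mathcal W$ any derivation.*

1. *If $a$ is a matrix over $P$, and $\eta,\xi$ are matrices over $\mathcal U$ with $\eta a=0$ and $a\xi=0$, then $\eta\,\delta(a)\,\xi=0$.*
2. *If $\sum T_i\,dp_i=0$, with $p_i\in P$ and $T_i\in\mathcal U\otimes\mathcal U^{op}$, then $\sum T_i\,\delta(p_i)=0$.*

Identities like (1) appear for free difference quotients in [MSW, CS]. The point here is that no regularity of $\delta$ is assumed. For group algebras, compare Mineyev–Shlyakhtenko [MS].

*Proof.* (1) Passing to $\begin{pmatrix}0&a\\ a^*&0\end{pmatrix}$ and rescaling, it suffices to show $q\,\delta(a)\,q=0$ when $a$ is a self-adjoint contraction with kernel projection $q$.

We may assume that $P$ is generated by finitely many elements $p_i$, since every element lies in a finite-dimensional subcomodule. Multiply $\delta$ on the right, in the ring $\mathcal W$, by $(1+\sum\delta(p_i)^*\delta(p_i))^{-1}$. This reduces us to the case $\delta(P)\subset\mathcal H$.

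*Approximation of $\delta$.* The space $A\otimes P\otimes A$, with the inner product given by $h^{\otimes3}$, is a unitary left $A$-comodule. For a finite set $K$ of irreducible representations, let $\Pi_K$ be the projection onto the corresponding isotypic components. It is orthogonal and preserves every subcomodule. Define
$$\phi(b\otimes p\otimes c)=(h\otimes h)\big(b\,\delta(p)\,c\big).$$
This functional is bounded on $A\otimes E\otimes A$ for each finite-dimensional subcomodule $E\subset P$. Hence $\phi\circ\Pi_K$ corresponds, by the same formula, to a linear map $\delta_K:P\to\mathcal H$. As $K$ increases, $\delta_K(p)\to\delta(p)$ in $\mathcal H$.

The Leibniz rule says that $\phi$ vanishes on the span of the elements
$$b\otimes pp'\otimes c-bp\otimes p'\otimes c-b\otimes p\otimes p'c .$$
This span is a subcomodule, because multiplication is a comodule map. So $\phi\circ\Pi_K$ also vanishes on it, and $\delta_K$ is a derivation.

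Fix $K$ and $b,c\in A$. By Frobenius reciprocity, $\Pi_K(b\otimes p\otimes c)=0$ for $p$ in all but finitely many isotypic components of $P$. These components are finite-dimensional and mutually orthogonal. Therefore
$$p\mapsto(h\otimes h)\big(b\,\delta_K(p)\,c\big)\quad\text{is }\|\cdot\|_2\text{-continuous}.\tag{3.1}$$

*Functional calculus.* Let $f_n(t)=t(1-t^2)^n$. Then $f_n\to0$ uniformly on $[-1,1]$. The divided differences
$$f_n^{[1]}(s,t)=\frac{f_n(s)-f_n(t)}{s-t}$$
are bounded by $3$ on $[-1,1]^2$, and they converge pointwise to the indicator function of $(0,0)$.

Let $L_a,R_a$ be the commuting left and right actions of $a$ on matrices over $\mathcal H$. By the spectral theorem,
$$\delta_K(f_n(a))=f_n^{[1]}(L_a,R_a)\,\delta_K(a)\longrightarrow q\,\delta_K(a)\,q .$$
Since $\|f_n(a)\|\to0$, (3.1) shows that this limit is zero. Letting $K$ increase proves (1).

(2) Write the relation as $\eta(da)\xi=0$, where $a$ is a matrix over $P$, and the row $\eta$ and the column $\xi$ each have $\mathbb C$-linearly independent entries. It then reads $\eta a\otimes\xi=\eta\otimes a\xi$, with summation over the matrix index.

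This tensor lies in $\operatorname{span}(\eta)\otimes\operatorname{span}(\xi)$, so it equals $\eta c\otimes\xi$ for a scalar matrix $c$. Hence $\eta(a-c)=0$ and $(a-c)\xi=0$. By (1), $\sum T_i\delta(p_i)=\eta\,\delta(a)\,\xi=0$. ∎

## 4. Derivations and regularity for $O_N^+$

In §§4–6, let $N\ge3$ and $A=\mathrm{Pol}(O_N^+)$. Write $x_j$ for the $j$-th column of $u$.

### 4.1. The Haar trace

We use two known results. First, each $u_{ij}$ has an atomless distribution [BCZ]. Second, odd moments vanish, and the Weingarten formula [BC] reads
$$h(u_{i_1j_1}\cdots u_{i_{2n}j_{2n}})=\sum_{\pi,\pi'}\delta_\pi(i)\,\delta_{\pi'}(j)\,W(\pi,\pi').$$
Here $\pi,\pi'$ run over noncrossing pairings, $W$ is a real symmetric matrix, and $\delta_\pi(i)$ is $1$ if $i$ is constant on the pairs of $\pi$ and $0$ otherwise. This has two consequences.

- **(H1)** The maps $u_{ij}\mapsto u_{ji}$ and $u_{ij}\mapsto u_{ij}^{op}$ extend to trace-preserving isomorphisms $M\to M$ and $M\to M^{op}$.
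- **(H2)** Let $a(u)=\sum u_{ij}\otimes a_{ij}$, where the $a_{ij}$ are matrices over a tracial von Neumann algebra. Then $\operatorname{rk}a(gu)=\operatorname{rk}a(u)$ for every *unitary* $g\in U_N$.

For (H2), note that $\bar g$ and $g$ alternate in the moments of $a(gu)^*a(gu)$, and that each pair of a noncrossing pairing joins an odd position to an even one.

Put $z_j=(u_{1j}+\mathrm i\,u_{2j})/\sqrt2$. Rotating the first two rows of $u$ gives a trace-preserving circle action $\alpha$. For it, $z_j$ has degree $1$, $z_j^*$ has degree $-1$, and $u_{ij}$ has degree $0$ for $i\ge3$. We define $\mathcal V$ and $\Lambda$ using this action. Put
$$\mu_{jk}=\sum_iu_{ij}\otimes u_{ik}=z_j\otimes z_k^*+\sum_{i\ge3}u_{ij}\otimes u_{ik}+z_j^*\otimes z_k\ \in\Lambda .\tag{4.1}$$

The $u_{ij}$ are invertible in $\mathcal U$, and so are the $z_j$, by (H2). By (H1), $\mu_{jk}$ has the same distribution as $\Delta(u_{jk})$, hence as $u_{jk}$. So $\mu_{jk}$ is invertible in $\mathcal W$.

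### 4.2. Derivations from a tree

Let $F=\langle s_1,\dots,s_N\mid s_j^2=e\rangle$. Setting $\deg u_{ij}=s_j$ defines a grading $A=\bigoplus_{g\in F}A_g$. We have $A_g^*=A_{g^{-1}}$ and $\Delta(A_g)\subset A\otimes A_g$. Invariance of $h$ then gives $h(A_g)=0$ for $g\ne e$.

Let $\Gamma_0$ be the Cayley tree of $F$, in which an edge labelled $j$ joins $y$ to $ys_j$. Let $\Gamma_1$ be the corresponding graph on $\langle s_1\rangle\backslash F$. It is a tree together with one loop, labelled $1$, at the root.

Given a vertex $o$ of either graph, a monomial $u_{i_1j_1}\cdots u_{i_nj_n}$ determines the walk from $o$ with labels $j_1,\dots,j_n$. The monomials whose walk is closed span a coideal subalgebra $A(o)$. The *$j$-th branch* at $o$ consists of the edge labelled $j$ at $o$ and everything beyond it.

For $\omega\in M_N(\mathcal W)$, let $c_j(\omega)\in\mathcal W^N$ be the $j$-th column of $u\omega$, and let $r_j(\omega)\in\mathcal W^N$ be the $j$-th row of $\omega u^t$. Call a pair $(c,r)$ of elements of $\mathcal W^N$ *$j$-admissible* if
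$$\sum_iu_{ij}c_i=\sum_ir_iu_{ij},\qquad \sum_ic_iu_{ij}=\sum_iu_{ij}r_i .\tag{4.2}$$
For the pair $(c_j(\omega),r_j(\omega))$, the first equation always holds, both sides being $\omega_{jj}$. The second says that
$$b_j(\omega):=\sum_k(\mu_{kj}\omega_{kj}-\mu_{jk}\omega_{jk})$$
vanishes. Call $\omega$ *balanced* if $b_j(\omega)=0$ for all $j$.

**Lemma 4.1.**

1. *If $b_j(\omega)=0$ for all $j$ outside a set $L$, then $\omega$ can be made balanced by changing only entries in $L\times L$.*
2. *Every $j$-admissible pair is $(c_j(\omega),r_j(\omega))$ for some balanced $\omega$.*

*Proof.* (1) We may assume $L\neq\emptyset$. Fix $l\in L$. For each $k\in L\setminus\{l\}$, add $\mu_{kl}^{-1}b_k(\omega)$ to $\omega_{kl}$. Now $b_k=0$ for all $k\ne l$. Since $\sum_kb_k=0$ identically, also $b_l=0$.

(2) Put $\omega_{kj}=\sum_iu_{ik}c_i$ and $\omega_{jk}=\sum_ir_iu_{ik}$. The first equation of (4.2) makes this consistent at $(j,j)$, and the second gives $b_j=0$. Apply (1). ∎

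**Lemma 4.2.** *Let $o$ be a vertex of $\Gamma_0$ or $\Gamma_1$. Let $\omega$ be balanced, with zero rows and columns for all indices in a set $I$. For $\Gamma_1$, assume one of the following:*

- *(i) the loop lies in a branch at $o$ indexed by $I$;*
- *(ii) $o$ is the root and $c_1(\omega)=-r_1(\omega)$.*

*Then there is a derivation $\delta:A(o)\to\mathcal W$ that kills all monomials whose walk stays in the branches indexed by $I$, and that satisfies, for all $j$,*
$$\delta(x_jx_j^t)=\sum_k\big(x_k\,\omega_{kj}\,x_j^t-x_j\,\omega_{jk}\,x_k^t\big).\tag{4.3}$$
*In case (ii), $\delta(x_1)=c_1(\omega)$.*

*Proof.* We choose balanced matrices $\omega^y$ at all vertices $y$, with $\omega^o=\omega$, such that
$$c_j(\omega^{y})=-r_j(\omega^{ys_j})\qquad\text{for all }y,j.\tag{4.4}$$
At the vertices $y\ne o$ in the branches indexed by $I$, take $\omega^y=0$. On the other branches, move outwards one edge at a time. If $(c,r)$ is $j$-admissible then so is $(-r,-c)$, so Lemma 4.1(2) supplies the next matrix. Hypothesis (i) or (ii) gives (4.4) at the loop.

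Consider matrices indexed by the vertices, with finitely many nonzero entries in each row and column, over the square-zero extension $A\oplus\mathcal W$. Let $\hat u_{ij}$ have entry $(u_{ij},(u\omega^y)_{ij})$ in position $(y,ys_j)$ for each $y$, and zeros elsewhere.

By (4.4), the $\mathcal W$-part of the $(y,y)$ entry of $\sum_j\hat u_{ij}\hat u_{kj}$ is
$$(u\omega^yu^t)_{ik}-(u\omega^yu^t)_{ik}=0 .$$
Likewise, the $\mathcal W$-part of the $(ys_j,ys_k)$ entry of $\sum_i\hat u_{ij}\hat u_{ik}$ is $-\omega^y_{jk}+\omega^y_{jk}=0$.

So $u_{ij}\mapsto\hat u_{ij}$ defines an algebra homomorphism on $A$. On $A(o)$, its $(o,o)$ entry is multiplicative and has the form $p\mapsto(p,\delta(p))$. This $\delta$ has the stated properties. ∎

**Lemma 4.3.** *For $j\ne k$, the matrix $m=\begin{pmatrix}u_{1j}&u_{1k}\\ u_{2j}&u_{2k}\end{pmatrix}$ is invertible over $\mathcal U$.*

*Proof.* Suppose not. Then $\eta m=0$ and $m\xi=0$ for some nonzero row $\eta$ and nonzero column $\xi=(\xi_j,\xi_k)^t$. By symmetry, assume $\xi_j\ne0$. Extend $\eta$ by zeros to a row of length $N$, so that $(\eta u)_j=(\eta u)_k=0$.

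For $l\notin\{j,k\}$, let $\omega_{lj}=1\otimes1$ and $\omega_{jl}=\mu_{jl}^{-1}\mu_{lj}$, with all other entries zero. This $\omega$ is balanced, so Lemma 4.2 on $\Gamma_0$ gives a derivation $\delta$ of $A_e$.

Let $D=\operatorname{diag}(u_{1j},u_{1k})$. Then $mD$ has entries in $A_e$. Proposition 3.1(1) and (4.3) give
$$0=\eta\,\delta(mD)\,D^{-1}\xi=(\eta u)_l\otimes\xi_j .$$
Thus $\eta u=0$, which contradicts the invertibility of $u$. ∎

### 4.3. Regularity

Let $\mathcal W_n$ be the degree $n$ part of $\mathcal W$ for the action $\alpha\otimes\mathrm{id}$, and put $\mathcal W^{\rm fin}=\bigoplus_n\mathcal W_n$. It contains $\Lambda$ as a graded subring. Comparing homogeneous components from the top down gives the following fact.

**(T)** *Let $S\in\mathcal W^{\rm fin}$, and let the top component of $\lambda\in\Lambda$ be a unit of $\Lambda$. If $S\lambda\in\Lambda$, then $S\in\Lambda$. If $S\lambda=0$, then $S=0$.*

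**Lemma 4.4.** *Let $j\ne k$ and $S\in\mathcal W$. If $S\mu_{jk}\in\Lambda$ and $S\mu_{kj}\in\Lambda$, then $S\in\Lambda$.*

*Proof.* Split $\mu=\mu_{jk}$ and $\nu=\mu_{kj}$ into components of degrees $1,0,-1$ as in (4.1). Consider their Sylvester matrix
$$\Sigma=\begin{pmatrix}\mu_{-1}&\nu_{-1}&0&0\\ \mu_0&\nu_0&\mu_{-1}&\nu_{-1}\\ \mu_1&\nu_1&\mu_0&\nu_0\\0&0&\mu_1&\nu_1\end{pmatrix}.$$
Replace $u$ by $\operatorname{diag}(1,t,\dots,t)\,u$ in the first tensor factor. This gives a polynomial $\Sigma(t)$. By (H2), it has the same rank as $\Sigma$ when $|t|=1$.

At $t=0$ the entries $\mu_0,\nu_0$ vanish. After a permutation of rows, $\Sigma(0)$ is the direct sum of two copies of
$$\frac1{\sqrt2}\begin{pmatrix}1\otimes z_k&1\otimes z_j\\ 1\otimes z_k^*&1\otimes z_j^*\end{pmatrix}\begin{pmatrix}u_{1j}\otimes1&0\\0&u_{1k}\otimes1\end{pmatrix}.$$
This is invertible by Lemma 4.3 and (H1). By Lemma 2.1, $\Sigma$ is invertible over $\mathcal W$.

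The matrix $\Sigma$ is homogeneous, so its inverse has entries in $\mathcal W^{\rm fin}$. Let $(\ell_0,\ell_0',\ell_1,\ell_1')^t$ be the second column of $\Sigma^{-1}$. Adding the four equations that this column satisfies gives
$$\mu(\ell_0+\ell_1)+\nu(\ell_0'+\ell_1')=1 .$$
Multiplying on the left by $S$ shows $S\in\mathcal W^{\rm fin}$. The top component $z_j\otimes z_k^*$ of $\mu$ is a unit of $\Lambda$, so (T) applies. ∎

## 5. Adding one edge at a time

**Proposition 5.1.** *For each $j$, the algebra $A_e\oplus A_{s_j}$ is integral.*

*Proof.* Permuting columns preserves $h$, so it suffices to treat $A_e\oplus A_{s_1}$.

Let $Y$ be a finite connected subgraph of $\Gamma_1$ containing the loop. For a vertex $o$ of $Y$, let $R(Y,o)$ be the span of the monomials whose walk from $o$ is closed and stays in $Y$. It is a graded subalgebra of $\mathcal V$. When $o$ is the root, these algebras form a directed family with union $A_e\oplus A_{s_1}$.

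If an edge of $Y$ labelled $j$ joins $o$ to $o'$, then $z_jR(Y,o')z_j\subset R(Y,o)$. So the integrality of $R(Y,o)$ does not depend on $o$. We prove it by induction on $Y$.

**Base case: $Y$ is the loop.** Here $R(Y,o)$ is generated by
$$y_1=z_1,\qquad y_2=z_1^*,\qquad y_i=u_{i1}\quad(i\ge3).$$
Put $\sigma_i=y_i^*\otimes1+1\otimes y_i^*$. The derivative of the relation $\sum y_i^*y_i=1$ is $\sum\sigma_i\,dy_i=0$.

A pair $(c,-c)$ is $1$-admissible exactly when $\sum_i(u_{i1}c_i+c_iu_{i1})=0$. So, by Lemmas 4.1(2) and 4.2(ii), every $(w_i)\in\mathcal W^N$ with $\sum\sigma_iw_i=0$ is of the form $(\delta(y_i))$ for a derivation $\delta$ of $A(o)$.

Suppose $\sum T_i\,dy_i=0$ with $T_i\in\Lambda$. By Proposition 3.1(2), $\sum T_iw_i=0$ for all such $(w_i)$. The element $\sigma_3$ has degree zero. It is invertible in $\mathcal W$, because its distribution is a convolution of atomless measures. Hence
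$$T_i=S\sigma_i\ \text{ for all }i,\qquad\text{where } S=T_3\sigma_3^{-1}\in\mathcal W^{\rm fin}.$$
The top component of $\sigma_2$ is the unit $z_1\otimes1$. By (T), $S\in\Lambda$, and $S=0$ if $T_2=0$.

In particular, the $dy_i$ with $i\ne2$ are $\Lambda$-independent. By Lemma 2.3 with $\mathcal D=\mathbb C$, and Lemma 2.2, these $y_i$ lie in a graded division ring $\mathcal D'$ with $\Lambda\,d\mathcal D'=\sum_{i\ne2}\Lambda\,dy_i$.

Now work over $\mathcal D'$ and take $\mathcal M=\mathcal D'+\mathcal D'y_2\mathcal D'$. The module $\widetilde{\mathcal M}$ is generated by $[y_2]$. We have $\sigma_2[y_2]=0$, since $y_1y_2+y_2y_1\in\mathcal D'$. If $T_2\,dy_2=0$ in $\Omega_{\mathcal D'}$, then $T_2\in\Lambda\sigma_2$ by the above, so $T_2[y_2]=0$.

By Lemmas 2.3 and 2.2, $\mathcal M$ lies in a skew field. This skew field contains $R(Y,o)$.

**Inductive step.** Let $Y'$ be obtained from $Y$ by adding the edge labelled $j$ at a vertex $o$. Then $R'=R(Y',o)$ is generated by $R=R(Y,o)$ and the entries of the projection $q=x_jx_j^t$.

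Let $I$ be the set of labels of the edges of $Y$ at $o$, and let $L$ be the complement of $I\cup\{j\}$. The projection
$$p=1-\sum_{k\in I}x_kx_k^t=q+\sum_{k\in L}x_kx_k^t$$
has entries in $R$. If $L=\emptyset$, then $R'=R$. So assume $L\neq\emptyset$.

By induction, $R$ lies in a graded division ring $\mathcal D$ with $\Lambda\,d\mathcal D=\Lambda\,dR$. For $k\in L$, define elements of $\Omega_{\mathcal D}$ by
$$\theta_k=x_k^t\,(dq)\,x_j,\qquad\theta_k'=x_j^t\,(dq)\,x_k .$$

*Claim. Suppose $\sum_{k\in L}(T_k\theta_k+T_k'\theta_k')=0$ with $T_k,T_k'\in\Lambda$. Then there is $S\in\Lambda$ with $T_k=S\mu_{kj}$ and $T_k'=S\mu_{jk}$ for all $k\in L$.*

To prove this, take any $w_k,w_k'\in\mathcal W$ with
$$\sum_{k\in L}(\mu_{kj}w_k+\mu_{jk}w_k')=0.\tag{5.1}$$
Set $\omega_{kj}=w_k$ and $\omega_{jk}=-w_k'$ for $k\in L$, with all other entries zero. Then $b_l(\omega)=0$ for $l\notin L$. Make $\omega$ balanced by Lemma 4.1(1).

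Lemma 4.2(i) gives a derivation of $A(o)$ with
$$\delta(R)=0,\qquad x_k^t\,\delta(q)\,x_j=w_k,\qquad x_j^t\,\delta(q)\,x_k=w_k' .$$
The assumed relation holds in $\mathcal V\otimes\mathcal V$ modulo $\Lambda\,dR$. So Proposition 3.1(2) gives $\sum(T_kw_k+T_k'w_k')=0$.

This holds for all solutions of (5.1), whose coefficients are invertible in $\mathcal W$. Hence $T_k=S\mu_{kj}$ and $T_k'=S\mu_{jk}$ for a single $S\in\mathcal W$. By Lemma 4.4, $S\in\Lambda$. This proves the claim.

Now factor $q=XX'$, where $X=x_jz_j^{-1}$ is a column and $X'=z_jx_j^t$ is a row. The entries of each span a graded subspace of $\mathcal V$. We adjoin them in turn.

*Adjoining $X$.* Let $\mathcal M=\mathcal D+\sum_i\mathcal DX_i\mathcal D$. In $\widetilde{\mathcal M}$, put $\varepsilon_k=x_k^t[X]z_j$.

The identities $pX=X$ and $(X_1+\mathrm iX_2)/\sqrt2=1$ give
$$[X]z_j=\sum_{k\in L\cup\{j\}}x_k\varepsilon_k,\qquad\sum_{k\in L\cup\{j\}}z_k\varepsilon_k=0 .$$
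So the $\varepsilon_k$ with $k\in L$ generate $\widetilde{\mathcal M}$.

For $k\in L$ we have $x_k^tq=0$. Together with $X=qX$, this shows that the image of $\varepsilon_k$ in $\Omega_{\mathcal D}$ is
$$x_k^t(dX)z_j=x_k^t(dq)Xz_j=\theta_k .$$
The $\theta_k$ are $\Lambda$-independent, because $T'_k=0$ forces $S=0$ in the claim.

By Lemmas 2.3 and 2.2, $\mathcal M$ lies in a graded division ring $\mathcal D'$ with
$$\Omega_{\mathcal D'}=\Omega_{\mathcal D}\Big/\sum_{k\in L}\Lambda\theta_k .\tag{5.2}$$

*Adjoining $X'$.* Work over $\mathcal D'$, and let $\mathcal M'=\mathcal D'+\sum_i\mathcal D'X_i'\mathcal D'$. In $\widetilde{\mathcal M'}$, put $\varepsilon_k'=z_j^{-1}[X']x_k$.

From $X'X=1$ we get $\varepsilon_j'=0$. From $X'p=X'$ we then get $[X']=z_j\sum_{k\in L}\varepsilon_k'x_k^t$. So the $\varepsilon_k'$ with $k\in L$ generate $\widetilde{\mathcal M'}$. Moreover, $\sum_iX_iX_i'=\sum_iu_{ij}^2=1$ gives
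$$\sum_{k\in L}\mu_{jk}\varepsilon_k'=0.\tag{5.3}$$

In $\Omega_{\mathcal D'}$ we have $dq=X\,dX'$, so $\varepsilon_k'$ maps to $\theta_k'$. Suppose $\sum T_k'\varepsilon_k'$ maps to zero. By (5.2) and the claim, $T_k'=S\mu_{jk}$ with $S\in\Lambda$. By (5.3), $\sum T_k'\varepsilon_k'=0$.

Thus Lemma 2.3 applies, and $\mathcal M'$ lies in a skew field. This skew field contains $R$ and the entries of $q=XX'$. So $R'$ is integral. ∎

## 6. Passing to the whole algebra

Let $D$ be the smallest skew field in $\mathcal U$ containing $A_e$. For $g\in F$, choose a monomial $r_g\in A_g$. It is invertible in $\mathcal U$. We have
$$r_gA_er_g^{-1}=(r_gA_er_g^*)(r_gr_g^*)^{-1}\subset D,$$
and similarly $r_g^{-1}A_er_g\subset D$. So $r_g$ normalizes $D$. In the same way, $A_gr_g^{-1}\subset D$.

Thus the spaces $\mathcal E_g=Dr_g\supset A_g$ form an $F$-graded ring $\mathcal E=\bigoplus_g\mathcal E_g$, in which nonzero homogeneous elements are invertible. We take ranks through the natural homomorphism $\mathcal E\to\mathcal U$.

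In this section, "graded" refers to $F$. Graded right $\mathcal E$-modules have bases in degree $e$, and $\dim$ denotes the size of a basis.

A **diagram** $V$ consists of the following data.

- A finite quiver $Q$ whose vertices are divided into sources and targets, with every arrow going from a source to a target.
- Labels $g_\beta\in F$ on the arrows, such that every nonempty reduced closed path in the underlying graph has nontrivial label. Labels are multiplied along a path, and inverted on arrows traversed backwards.
- Finite-dimensional graded right $\mathcal E$-modules $V_v$ at the vertices.
- For each arrow $\beta:v\to w$, an $\mathcal E$-linear map $a_\beta:V_v\to V_w$ that sends degree $g$ to degree $g_\beta g$.

The *total map* $a=\sum_\beta a_\beta$ goes from the sum of the source modules to the sum of the target modules. For a family $E=(E_v)$ of graded submodules, put
$$\operatorname{def}E=\sum_{v\text{ source}}\dim E_v-\sum_{w\text{ target}}\dim E_w .$$
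We call $E$ a *subdiagram* if it is preserved by all $a_\beta$. Let $\kappa(V)\ge0$ be the maximum of $\operatorname{def}E$ over subdiagrams. Since
$$\operatorname{def}(E+E')+\operatorname{def}(E\cap E')=\operatorname{def}E+\operatorname{def}E',$$
there is a smallest and a largest subdiagram attaining this maximum.

**Proposition 6.1.** *For every diagram, $\operatorname{null}a=\kappa(V)$.*

The proof combines induction through infinite cyclic covers, familiar from the theory of locally indicable groups [JL], with the idea of Langton's semistable reduction [La].

*Proof.* Restricting $a$ to a subdiagram gives $\operatorname{null}a\ge\kappa(V)$. For the converse we make two reductions.

If $\kappa(V)>0$, let $E$ be the smallest maximizer, and choose a source $v$ with $E_v\neq0$. Replace $V_v$ by a graded hyperplane not containing $E_v$. This lowers $\kappa$, and it lowers the nullity by at most one. So we may assume $\kappa(V)=0$.

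If now $\operatorname{def}V<0$, let $E$ be the largest maximizer. There is a target $w$ with $E_w\ne V_w$. Divide $V_w$ by a graded line not contained in $E_w$. Then $\kappa$ remains zero, and the nullity does not decrease.

So it suffices to show that $a$ is invertible when $V$ is *semistable*, meaning $\kappa(V)=\operatorname{def}V=0$. Discard vertices carrying the zero module, and let $n=\sum_v\dim V_v$. We use lexicographic induction on
$$(n,\ \ n-\#\text{vertices},\ \ \#\text{arrows}).$$

Suppose there is a proper nonzero subdiagram $E$ with $\operatorname{def}E=0$. Then $E$ and $V/E$ are semistable and $a$ is block triangular, so we are done by induction. Assume that there is no such $E$. In particular, $Q$ is connected.

*Case 1: $Q$ is a tree.* Choose a leaf.

If it is a source, a graded line there and its image form a nonzero subdiagram with $\operatorname{def}\ge0$. This subdiagram must be $V$.

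If it is a target, take a graded hyperplane there, its preimage at the adjacent source, and the full modules elsewhere. This is a proper subdiagram with $\operatorname{def}\ge0$, so it must be zero.

In both situations $a$ is an isomorphism between two lines.

*Case 2: some arrow $\gamma$ lies on a cycle.* Let $a(t)$ be the total map with $a_\gamma$ replaced by $ta_\gamma$. We first show that
$$\operatorname{rk}a(t)=\operatorname{rk}a\qquad(|t|=1).\tag{6.1}$$
Shift the gradings of the $V_v$ so that a spanning tree avoiding $\gamma$ has trivial labels. The remaining labels freely generate a subgroup $F'\le F$. Let $\chi$ be the character of $F'$ that sends $g_\gamma$ to $t$ and the other free generators to $1$.

Multiplication by $\chi(g)$ on $A_g$ is a trace-preserving $*$-automorphism of $\bigoplus_{g\in F'}A_g$. Its extension to affiliated operators fixes $D$, so it multiplies $\mathcal E_g$ by $\chi(g)$. In bases of degree $e$, it sends $a$ to $a(t)$. This proves (6.1).

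Next consider increasing sequences $(E^k)_{k\in\mathbb Z}$ of families of graded submodules, equal to $0$ for $k\ll0$ and to $V$ for $k\gg0$, such that
$$a_\beta E^k\subset E^k\quad(\beta\ne\gamma),\qquad a_\gamma E^k\subset E^{k+1}.$$
The sequence with a single jump is an example.

If $E^k=E^{k+1}$, then $E^k$ is a subdiagram, so $\operatorname{def}E^k\le0$. There are at most $n$ other indices $k$. Hence the integer $\sum_k\operatorname{def}E^k$ is at most $n^2$. Choose a sequence that maximizes it.

The quotients $E_v^k/E_v^{k-1}$ form a diagram $\operatorname{gr}V$ with vertices $(v,k)$. In it, the lifts of $\gamma$ raise $k$ by one, and the other arrows preserve $k$. Its quiver is part of a covering of $Q$, so the condition on labels holds.

The diagram $\operatorname{gr}V$ is semistable. Indeed, the preimages in the $E^k$ of a subdiagram $E'\subset\operatorname{gr}V$ form another sequence of the allowed kind. Its sum is $\sum_k\operatorname{def}E^k+\operatorname{def}E'$, so $\operatorname{def}E'\le0$ by maximality.

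The diagram $\operatorname{gr}V$ has total dimension $n$. Either it has more nonzero vertices than $V$, or each vertex of $Q$ occurs at exactly one level $k$. In the second situation, the arrows of a cycle through $\gamma$ cannot all survive, so $\operatorname{gr}V$ has fewer arrows. By induction, the total map $\operatorname{gr}a$ is invertible.

Finally, split the filtrations and conjugate $a(t)$ by the scalars $t^{-k}$ on the $k$-th summands. The block from level $k$ to level $l$ is multiplied by $t^{k-l}$ for $\beta\ne\gamma$, and by $t^{k+1-l}$ for $\gamma$. We obtain a polynomial in $t$ with constant term $\operatorname{gr}a$. By Lemma 2.1 and (6.1), $a$ is invertible. ∎

**Proof of Theorem A for $O_N^+$, $N\ge3$.** Let $\sigma$ be the trace-preserving automorphism $u\mapsto-u$. It acts by $1$ on $\mathcal E_e$ and by $-1$ on $\mathcal E_{s_j}$, so the ring $D_j=\mathcal E_e\oplus\mathcal E_{s_j}$ embeds in $\mathcal U$. By Proposition 5.1, $D_j$ is a domain. It has dimension two over $D$, so it is a skew field.

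The kernel of a matrix over $A$ is the solution module of a linear system. Introduce a new unknown for each partial product of a monomial with an unknown. Every equation then either has scalar coefficients or has the form $\xi'=u_{ij}\xi$. The solution module is unchanged up to isomorphism.

So it suffices to treat a matrix $a$ with $n$ columns whose rows fall into blocks
$$a_j=a_j^0+a_j^1\qquad(j=1,\dots,N),$$
where $a_j^0$ has entries in $\mathcal E_e$ and $a_j^1$ has entries in $\mathcal E_{s_j}$. Let $m_j$ be the number of rows of $a_j$.

Form a diagram with two sources $V_\pm=\mathcal E^n$ and $N$ targets $W_j=\mathcal E^{m_j}\oplus\mathcal E^{m_j}$. Grade the targets by $(W_j)_g=\mathcal E_g^{m_j}\oplus\mathcal E_{s_jg}^{m_j}$. The arrows are
$$V_+\to W_j,\ \ \xi\mapsto(a_j^0\xi,\,a_j^1\xi),\qquad\quad V_-\to W_j,\ \ \xi\mapsto(a_j^1\xi,\,a_j^0\xi),$$
with labels $e$ and $s_j$ respectively. The condition on labels holds because $s_1s_2,\dots,s_1s_N$ freely generate a free subgroup of $F$.

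Taking sums and differences of coordinates transforms the total map into $a\oplus\sigma(a)$. By Proposition 6.1,
$$2\operatorname{null}a=\dim E_++\dim E_--\sum_j\dim E_j,\tag{6.2}$$
where $E$ is the largest maximizer.

Exchange $V_+$ with $V_-$, and apply the flip $\varsigma(w,w')=(w',w)$ on each $W_j$. This permutes the subdiagrams and preserves $\operatorname{def}$, so it fixes $E$. Thus $E_+=E_-$ and $\varsigma E_j=E_j$.

The degree $e$ part of $E_j$ is therefore a right vector space over $D_j$: let $r\in D$ act by $w\mapsto wr$, and let $r\in\mathcal E_{s_j}$ act by $w\mapsto\varsigma(w)r$. So its dimension over $D$, which is $\dim E_j$, is even.

The right side of (6.2) is thus even, and $\operatorname{null}a\in\mathbb Z$. ∎

## 7. Free products and the remaining statements

**Proof of Theorem B.** Let $A_1,A_2$ be the Hopf algebras of two quantum groups with the Atiyah property. By Wang [W], $A_1*A_2$ is the Hopf algebra of a compact quantum group whose Haar state is the free product trace. Let $\mathcal U$ be its algebra of affiliated operators.

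Lemma 2.2, with the trivial circle action, gives skew fields $A_i\subset D_i\subset\mathcal U$ with $dD_i\subset\mathcal U(dA_i)\mathcal U$.

There is a derivation $A_1*A_2\to\mathcal W$ that is $0$ on $A_1$ and $d$ on $A_2$. Proposition 3.1(2), applied to it, gives
$$\mathcal U(dA_1)\mathcal U\cap\mathcal U(dA_2)\mathcal U=0.\tag{7.1}$$

Introducing new unknowns as in §6, it suffices to treat $a=\begin{pmatrix}a_1\\ a_2\end{pmatrix}$ with $a_i$ over $D_i$. Let $\xi$ be its kernel projection.

If a nonzero scalar row kills $\xi$, we can restrict $a$ to the corresponding scalar hyperplane without changing its kernel. So assume that the rows of $\xi$ are $\mathbb C$-linearly independent. After deleting redundant rows, assume also that each $a_i$ is right invertible over $D_i$.

Suppose $\eta_1a_1+\eta_2a_2=0$. Then $\eta_1(da_1)\xi+\eta_2(da_2)\xi=0$. By (7.1), for $i=1,2$,
$$0=\eta_i(da_i)\xi=\eta_ia_i\otimes\xi .$$
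Hence $\eta_ia_i=0$, and so $\eta_i=0$. Thus the rank of $a$ is its number of rows. ∎

**End of the proof of Theorem A.** We use a theorem of Banica [Ba, Theorem 1]. Let $H$ be $O_N^+$ or $O_J^+$, with fundamental matrix $u$, and let $w$ be the generator of $\mathbb C[\mathbb Z]$. Then $v_{ij}\mapsto wu_{ij}$ is a trace-preserving embedding
$$\mathrm{Pol}(U_N^+)\subset\mathbb C[\mathbb Z]*\mathrm{Pol}(H).$$

A connected compact Lie group has the Atiyah property, since a matrix of real-analytic functions on it has almost everywhere constant rank. This applies to the circle, and to $O_J^+=SU(2)$ when $N=2$. So Theorem B gives the Atiyah property for $U_N^+$. Here we take $H=O_N^+$ for $N\ge3$ and $H=SU(2)$ for $N=2$.

It remains to treat $H=O_J^+$ and $H=O_2^+$. The even part of $\mathrm{Pol}(H)$ is generated by the elements
$$u_{ij}^*u_{kl}=(wu_{ij})^*(wu_{kl}).$$
It therefore lies in $\mathrm{Pol}(U_N^+)$ and is integral. In particular $u_{11}^*u_{11}$, and hence $u_{11}$, is invertible in $\mathcal U$.

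Let the circle act by left multiplication on $u$: by $\operatorname{diag}(t1_{N/2},\bar t1_{N/2})$ for $O_J^+$, and by rotations for $O_2^+$. The span of the generators lies in degrees $\pm1$.

Given a homogeneous matrix, multiply its rows of odd degree on the left, and its columns of odd degree on the right, by $u_{11}$. The result has the same rank and has entries in the even part, so this rank is an integer. Lemma 2.2 completes the proof, and it also gives the skew field $\mathbb D$ in all cases. ∎

**Proof of Corollary C.** If $y\in\mathbb D$ and $\lambda\in\mathbb C$ are distinct, then $y-\lambda$ is invertible in $\mathcal U$. This gives (1).

For (2), $\mathcal U$ is flat over $M$, and $\mathcal U\otimes_M-$ preserves dimension [R]. It is also flat over $\mathbb D$. Therefore
$$\mathcal U\otimes_M\operatorname{Tor}_k^{\mathrm{Pol}(G)}(M,X)\cong\mathcal U\otimes_{\mathbb D}\operatorname{Tor}_k^{\mathrm{Pol}(G)}(\mathbb D,X),$$
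and the right side is a free $\mathcal U$-module. ∎

**Proof of Corollary D.** Let $B$ be the even part of $\mathrm{Pol}(O_n^+)$. By [BBC] (see also [BEHY, §3]), $\mathrm{Pol}(S_{n^2}^+)$ is the twist of $B$ by a nondegenerate $2$-cocycle on the dual $\hat K$ of a subgroup $K\cong\mathbb Z_n^2$.

The algebra $B$ is graded by $\hat K\times\hat K$. Let $\chi\mapsto w_\chi\in M_n(\mathbb C)$ be the irreducible projective representation with this cocycle. For $b$ of degree $(\chi,\psi)$, the formula $b\mapsto w_\chi\otimes b\otimes\bar w_\psi$ defines a trace-preserving $*$-embedding of the twist in $M_n\otimes B\otimes M_n$, with normalized traces.

By Theorem A, all ranks lie in $n^{-2}\mathbb Z$. The generators of $S_{n^2}^+$ are projections of trace $n^{-2}$, so every non-negative multiple occurs. ∎
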